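\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On moments of degree four twisted by Gauss sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fourth moment of Dirichlet $L$-functions to a prime modulus $q$, and the second moment of twisted modular $L$-functions, are equidistributed with respect to the angle of the Gauss sum. We also find an asymptotic for the mean of $L(\frac12,\chi)^3\overline{L(\frac12,\chi)}$. The main tool is a bound for bilinear forms in hyper-Kloosterman sums which beats the large sieve for all lengths up to $q^{1-\delta}$.
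\end{abstract}

\maketitle

\section{Introduction}

Heath-Brown \cite{hb} showed that, as $q\to\infty$ through the primes,
\begin{align}
\label{fourth} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}|L(\thalf,\chi)|^4\sim\frac{(\log q)^4}{2\pi^2},
\end{align}
the sum being over the $\varphi^*(q)=q-2$ primitive characters. Young \cite{you} found the lower order terms with a power saving error. For a holomorphic or Maass Hecke cusp form $f$ for $SL_2(\mathbb{Z})$, Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{bfkmm} evaluated the mean of $L(\frac12,f\otimes\chi)\overline{L(\frac12,\chi)}^2$, and Khan and Zhang \cite{kz} sharpened their error term. Kowalski, Michel and Sawin \cite{kms} proved
\begin{align}
\label{second} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}|L(\thalf,f\otimes\chi)|^2\sim\frac{2L(1,\mathrm{sym}^2f)}{\zeta(2)}\log q,
\end{align}
again with a power saving, recently improved by Blomer and Pascadi \cite{bp}.

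These moments have degree four, and in each of them exactly half of the product is conjugated. This makes the root numbers cancel, so that the normalized Gauss sum
\[
\g(\chi)=q^{-\frac12}\sum_{x\bmod q}\chi(x)e(x/q),\qquad e(x)=e^{2\pi ix},
\]
does not enter. Any other pattern of conjugates introduces a power of $\g(\chi)$, as does any question about the argument of the central value. Such questions were studied by Hough \cite{hou}, Blomer et al.\ \cite{bfkmms}, Berta and zur Verth \cite{bv} and Earnst \cite{ear}, who insert Gauss sums into moments of smaller degree. The Gauss sums are equidistributed on the unit circle by work of Deligne (see \cite{kat1}), but this does not say how \eqref{fourth} and \eqref{second} are distributed, since a set of characters of density zero can carry the whole moment. Our aim is to treat degree four.

\begin{theorem}\label{main}
Let $I$ be an arc of the unit circle of length $|I|>0$. As $q\to\infty$ through the primes,
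\begin{align*}
\frac{1}{\varphi^*(q)}\summ_{\substack{\chi\bmod q\\ \g(\chi)\in I}}|L(\thalf,\chi)|^4&\sim\frac{|I|}{2\pi}\cdot\frac{(\log q)^4}{2\pi^2},\\
\frac{1}{\varphi^*(q)}\summ_{\substack{\chi\bmod q\\ \g(\chi)\in I}}|L(\thalf,f\otimes\chi)|^2&\sim\frac{|I|}{2\pi}\cdot\frac{2L(1,\mathrm{sym}^2f)}{\zeta(2)}\log q.
\end{align*}
More precisely, for every fixed integer $k\neq0$ we have
\begin{align}
\label{twist1} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}\g(\chi)^k|L(\thalf,\chi)|^4&\ll(\log q)^{\frac{15}{4}+\epsilon},\\
\label{twist2} \frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}\g(\chi)^k|L(\thalf,f\otimes\chi)|^2&\ll(\log q)^{\frac34+\epsilon},
\end{align}
and these bounds also hold for the even and the odd characters separately.
\end{theorem}

The case $k=1$ of \eqref{twist1} amounts to conjugating one factor out of four. Here we can extract a main term.

\begin{theorem}\label{mixed}
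For prime $q$ we have
\[
\frac{1}{\varphi^*(q)}\summ_{\chi\bmod q}L(\thalf,\chi)^3\,\overline{L(\thalf,\chi)}=\frac{(\log q)^3}{6}+O\big((\log q)^{\frac52+\epsilon}\big).
\]
\end{theorem}

Both theorems depend on the hyper-Kloosterman sums
\[
\Kl_r(x)=q^{\frac{1-r}{2}}\sum_{u_1\cdots u_r\equiv x\bmod q}e\Big(\frac{u_1+\dots+u_r}{q}\Big).
\]
For $\mu,\nu\in\{\pm1\}$, $q\nmid a$ and $1\le M,N<q$, the large sieve (here simply Plancherel's identity) gives
\begin{align}
\label{trivial} S:=\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_n\Kl_r(am^\mu n^\nu)\ll q^{\frac12}\|\alpha\|\|\beta\|,
\end{align}
where $\|\cdot\|$ is the $\ell^2$ norm. When $M=N$, the estimates of \cite{kms,fkms} improve on \eqref{trivial} only for $N$ not much larger than $q^{1/2}$. More is known for the kernel $\Kl_2(amn)$, which comes from a representation of $SL_2(\Fq)$. For that kernel \cite{bp} reaches $N<q^{7/12-\epsilon}$, and longer ranges are accessible through expansion in this group \cite{shk,ded}. The kernels that we need have no such description.

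\begin{theorem}\label{bilinear}
Let $q$ be prime, $r\ge2+\frac{\mu+\nu}{2}$, $H>1$ and $M,N\le q/H$. There is $c=c(r)>0$ such that
\[
S\ll_r q^{\frac12}\|\alpha\|\|\beta\|\exp\Big(-\frac{c(\log H)^2}{\log q\,\log\log q}\Big).
\]
If $\mu\ne\nu$, the factor $\log\log q$ may be omitted. If $\mu=\nu=1$, then $(\log H)^2$ may be replaced by $\log(q/M)\log(q/N)$.
\end{theorem}

The savings in Theorems \ref{main} and \ref{mixed} are logarithmic, because Theorem \ref{bilinear} gives nothing when $M$ and $N$ are very close to $q$. In particular, for the mean of $L(\frac12,\chi)^4$ we obtain only the upper bound \eqref{twist1} with $k=2$, and not an asymptotic.

\section{Sketch}

The approximate functional equation writes $L(\frac12,f\otimes\chi)$ as $A+\g^2\overline A$, up to a sign, where $A$ is a Dirichlet polynomial of length $q$. Thus \eqref{twist2} involves the means of
\[
\g^k|A|^2,\qquad \g^{k-2}A^2,\qquad \g^{k+2}\overline A^2.
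\]
These are the three types of sum in Theorem \ref{bilinear}. The terms of $A$ beyond $q/H$ have small mean square and can be discarded, much as in \cite{hb}.

To prove Theorem \ref{bilinear} we estimate a $p$-th moment of singular values, with $p$ of order $\log q/\log H$. Such moments were used for $\Kl_2$ by Pascadi \cite{pas} and in \cite{bp}. After Fourier expansion of the conditions $m,n\le q/H$, the moment becomes an average of exponential sums in $2rp$ variables. We prove square root cancellation in each sum whose frequencies are distinct. For $\mu=\nu=1$ these sums are nondegenerate in the sense of Adolphson and Sperber \cite{as} and Denef and Loeser \cite{dl}. In the other cases they degenerate along one or two lines at infinity, and we have to compute the weights that these lines contribute. Repeated frequencies are removed by an inclusion--exclusion argument modelled on that of Pisier \cite{pis}.

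This bounds the $p$-th moment by $C^p$, which says that there are few large singular values but does not exclude them. Following the pattern of Sarnak and Xue \cite{sx}, we finish by showing that one large singular value forces many. Here the multiplicity comes from the identities
\[
\Kl_r(am\overline n)=\Kl_r\big(a(dm)\overline{(dn)}\big),\qquad \Kl_r(amn)=\Kl_r\big(a\overline d(d_1m)(d_2n)\big)\quad(d_1d_2=d).
\]
In the first we let $d$ run over small primes. In the second we fix an integer $d$ with many prime factors and vary its factorization.

\section{Proofs of the theorems}

\subsection{Preliminaries}
We assume that $q$ is a large prime and put $\Lambda=\log q$. Implied constants may depend on $f,k,r,\epsilon$ and on an arbitrarily large exponent $A$. Fix $\kappa\in\{0,1\}$, and let $\E$ denote $\frac{2}{q-1}$ times the sum over primitive $\chi$ with $\chi(-1)=(-1)^\kappa$. For $q\nmid n$ and $r\ge1$, orthogonality gives
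\begin{align}
\label{orth0} \E\,\overline\chi(n)&=1_{n\equiv1}+(-1)^\kappa1_{n\equiv-1}+O(q^{-1}),\\
\label{orth} \E\,\g(\chi)^r\overline\chi(n)&=q^{-\frac12}\big(\Kl_r(n)+(-1)^\kappa\Kl_r(-n)\big)+O(q^{-\frac32}),\\
\label{ls} \E\Big|\sum_{n\le X}a_n\chi(n)\Big|^2&\ll\Big(1+\frac Xq\Big)\sum_{n\le X}|a_n|^2.
\end{align}
The Hecke eigenvalues of $f$ satisfy
\begin{align}
\label{rs} \sum_{n\le x}\lambda_f(n)^2\ll x,\qquad \sum_{n\le x}\lambda_f(n)^4\ll x(\log2x)^{O(1)},
\end{align}
by Rankin--Selberg theory for $f$ and its symmetric square \cite{gj}. We also have Wilton's bound (\cite[Theorem 5.3]{iwa1}, \cite[Theorem 8.1]{iwa2}), uniformly for real $\xi$:
\begin{align}
\label{wilton} \sum_{n\le x}\lambda_f(n)e(n\xi)\ll x^{\frac12}(\log2x)^{O(1)}.
\end{align}

Let $T=T_a$ be the matrix $\big(q^{-1/2}\Kl_r(ax^\mu y^\nu)\big)_{x,y\in\Fq^\times}$. Its singular values are the numbers $|\g(\chi)|^r$, so $\|T\|\le1$. Let $e_h$ be the diagonal matrix with entries $e(hx/q)$. We always assume that $r\ge2+\frac{\mu+\nu}2$ and, by symmetry, that $\mu\ge\nu$.

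\subsection{Some known results}
Cohomology is taken over $\overline{\mathbb{F}}_q$ with $\Ql$ coefficients, and $\cL(\Phi)$ is the Artin--Schreier sheaf with trace function $e(\Phi/q)$. Besides the trace formula, duality and base change, we use the following facts.

\begin{enumerate}
\item The weights of $H^i_c(G,\cL(\Phi))$ are integers not exceeding $i$, and $|\Kl_r|\le r$ (Deligne \cite{del}; see also \cite{kat1}).
\item A constructible sheaf on an affine variety of dimension $n$ has no cohomology in degree greater than $n$. The same holds for the stalks of $Rj_*$ when $j$ is an affine open immersion of $n$-dimensional varieties (Artin).
\item If $G\subset\A^{N}$ is defined by $O(N)$ equations of bounded degree and $\Phi$ is linear, then $\sum_i\dim H^i_c(G,\cL(\Phi))\le e^{O(N)}$ (Katz \cite[Theorem 12]{kat2}).
\item If $\iota$ is the inclusion of the torus in a normal toric variety, then on an orbit of codimension $d$ the sheaf $R^i\iota_*\Ql$ is constant with fibre $H^i(\mathbb{G}_m^d)$.
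\end{enumerate}

\begin{lemma}\label{laumon}
Let $s$ be a regular function on a variety $Z$, and let $\cK$ be a constructible complex on $\{s\ne0\}$. Write $j$ for the inclusion of the locus $s\neq0$ in $Z$ or in a product with $Z$.

\emph{(a)} On $\A^1_b\times Z$, the complex $Rj_*(\cL(b/s)\otimes\cK)$ vanishes along $s=0$.

\emph{(b)} On $\A^2_{a,b}\times Z$, the restriction of $Rj_*(\cL(ab/s)\otimes\cK)$ to $s=0$ is supported on $a=b=0$, where it equals $(Rj_*\cK)(-1)[-2]$.
\end{lemma}
\proof
By Laumon \cite[Th\'eor\`eme 1.3.1.2]{lau}, the extension by zero of $\cL(bb')$ to $\A^1\times\mathbb{P}^1$ is universally locally acyclic over $\mathbb{P}^1$. Hence tensoring with its pullback by $1/s:Z\to\mathbb{P}^1$ commutes with $Rj_*$. This gives (a).

For (b), take the direct image to $\mathbb{P}^2\times Z$. At a finite point with $a\ne0$ the phase is $b/(s/a)$. In the chart $a=1/c$, $b=b'/c$ it is $b'/(c^2s)$. By (a) and symmetry, the restriction to $s=0$ is supported at the origin. Now apply proper base change to the projection to $Z$, using $R\Gamma(\A^2,\cL(ab))=\Ql(-1)[-2]$.
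\endproof

\subsection{A trace estimate}
In this subsection the index $i$ runs over $\mathbb{Z}/p\mathbb{Z}$.

\begin{lemma}\label{trace}
Let $p\ge2$, $g_i=J_i-J_{i-1}$ and $h_i=K_i-K_{i-1}$, where $J_1,\dots,J_p\in\Fq$ are distinct and $K_1,\dots,K_p\in\Fq$ are distinct. Then, for some $C=C(r)$,
\[
\Big|\tr\prod_{i=1}^pe_{g_i}Te_{h_i}T^*\Big|\le C^p.
\]
If $\mu=\nu=1$, this holds for arbitrary nonzero $g_i,h_i$.
\end{lemma}
\proof
After rescaling the $h_i$ we may take $a=1$. Let $G$ be the torus with coordinates $x_i,y_i,u_{ij},v_{ij}$ ($1\le j\le r$) subject to
\[
\prod_ju_{ij}=x_i^\mu y_i^\nu,\qquad\prod_jv_{ij}=x_{i+1}^\mu y_i^\nu.
\]
It has even dimension $n=2rp$, and the trace equals $q^{-n/2}\sum_{G(\Fq)}e(\Phi/q)$, where
\[
\Phi=\sum_i(g_ix_i+h_iy_i)+\sum_{i,j}(u_{ij}-v_{ij}).
\]
Let $\cV$ be the closure of $G$ in the affine space with these coordinates, and let $\cF$ be the extension of $\cL(\Phi)$ by zero from $G$ to $\cV$. Let $\partial$ be the part at infinity of the projective closure of $\cV$. Let $\cB$ be the restriction to $\partial$ of the derived direct image of $\cF$. We have the exact sequence
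\begin{align}
\label{les} H^{d}(\cV,\cF)\to H^{d}(\partial,\cB)\to H^{d+1}_c(G,\cL(\Phi))\to H^{d+1}(\cV,\cF),
\end{align}
whose last term vanishes for $d\ge n$. So the cohomology above the middle degree is controlled by $\cB$.

We shall also use these objects for $p=1$, $g_1=0$, $h_1\ne0$, and we call this case the \emph{model}. By rescaling $x_1$ and $y_1$ we see that the model does not depend on $h_1$.

\smallskip
\emph{Step 1: the support of $\cB$.} Let $P\in\partial$ have homogeneous coordinates $X_i,Y_i,U_{ij},V_{ij}$. In a standard affine chart $\Omega$ containing $P$ we have $\Phi=F/s$, where $s=0$ defines $\partial$. Pull back by the action $G\times\Omega\to\Omega$, which is smooth. The phase becomes $F(\gamma,z)/s(z)$, where $F(\gamma,z)$ is obtained by multiplying each term of $F(z)$ by the corresponding coordinate of $\gamma\in G$.

If $d_\gamma F(1,P)\ne0$, then $(F,z):G\times\Omega\to\A^1\times\Omega$ is smooth at $(1,P)$, and Lemma \ref{laumon}(a) gives $\cB_P=0$. Otherwise we call $P$ degenerate. This means that $U_{ij}=\theta_i$ and $V_{ij}=\theta_i'$ do not depend on $j$, and that
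\begin{align}
\label{crit} g_iX_i=\mu(\theta'_{i-1}-\theta_i),\qquad h_iY_i=\nu(\theta_i'-\theta_i).
\end{align}

\smallskip
\emph{Step 2: the degenerate points.} Form a cycle with vertices $x_1,y_1,\dots,x_p,y_p$. Label the edge $x_iy_i$ by $\theta_i$ and the edge $y_ix_{i+1}$ by $\theta_i'$. By \eqref{crit}, the coordinate at a vertex is nonzero exactly when its two labels differ. In particular some label is nonzero.

Write $P$ as the limit of a formal arc in $G$. Let $\deg$ be the order of the pole along this arc, scaled so that its maximum over the coordinates is $1$. The coordinates that are nonzero at $P$ are those of degree $1$. An edge with nonzero label therefore has
\[
\mu\deg x+\nu\deg y=r.
\]
If $\mu=\nu=1$ this is impossible, since $r\ge3$. Then $\cB=0$, and the lemma follows from \eqref{les} and facts (1)--(3).

From now on $\nu=-1$. Take a maximal connected set of edges with nonzero labels. Along it $\deg x$ and $\deg y$ are constant and not both $1$, and $\deg y<1$ if $\mu=1$. Suppose that $\deg y<1$. Then $Y_i=0$ and $\theta_i=\theta_i'$ at each of its $y$-vertices. Since $(x_{i+1}/x_i)^\mu=\prod_jv_{ij}/u_{ij}$, all its $X_i$ have a common value $X$.

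If this set of edges is not the whole cycle, it is a path from some $x_{c+1}$ to some $x_d$, and $X\ne0$. Summing \eqref{crit} along the path gives $(J_d-J_c)X=0$. Hence $d=c$, and the path contains every $x$-vertex. In either case $P$ lies on the projective line
\[
\Gamma:\qquad Y_i=0,\quad X_i=X,\quad U_{ij}=V_{ij}=\theta-\mu J_iX.
\]
If $\mu=-1$, the alternative $\deg x<1$ gives a second line $\Gamma'$, with the roles of $x,J$ and $y,K$ exchanged. Everything we prove for $\Gamma$ then applies to $\Gamma'$. In the model, \eqref{crit} shows directly that every degenerate point lies on $\Gamma$.

Let $O\in\Gamma$ be the point $X=0$, which is where $\Gamma$ meets $\Gamma'$. Let $P_i$ be the point $\theta=\mu J_iX$. These points are distinct, and we write $\Gamma^0$ for their complement in $\Gamma$.

\smallskip
\emph{Step 3: $\cB$ on $\Gamma^0$ and at $O$.} Work in the chart where all $U_{ij},V_{ij}$ are nonzero, and put
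\[
s=1/u_{11},\quad w_{ij}=su_{ij},\quad t_{ij}=v_{ij}/u_{ij},\quad X=sx_1,\quad Y=sy_1\prod_jw_{1j}.
\]
We have $w_{11}=\prod t_{ij}=1$, and the ratios $x_i/x_1$, $y_i/y_1$ are monomials in $w,t$. So the chart is the product of the torus with coordinates $(w_{ij},t_{ij})_{(i,j)\ne(1,1)}$ and a surface $\Sigma$. This surface is $Y=Xs^r$ if $\mu=1$, and $XY=s^{r+2}$ if $\mu=-1$.

Since $\sum g_i=0$, both $\sum g_ix_i/x_1$ and $1-t_{11}$ are Laurent polynomials in $t$ vanishing at $t=1$. Hence
\begin{align}
\label{local} s\Phi=\sum_{(i,j)\ne(1,1)}(1-t_{ij})\big(w_{ij}+C_{ij}(t,X)\big)+YB(w,t)
\end{align}
with regular functions $C_{ij}$ and $B$. Where $X\ne0$, the function $Y/s=X^\mu s^{r-\mu}$ is regular and vanishes on $\partial$, because $r>\mu$. So the last term of \eqref{local} does not affect $\cB$ there. Take $1-t_{ij}$ and $w_{ij}+C_{ij}$ as coordinates and apply Lemma \ref{laumon}(b) repeatedly. We find that the only cohomology sheaves of $\cB$ on $\Gamma^0$ are
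\begin{align}
\label{generic} \Ql(1-n/2)\ \text{in degree }n-2,\qquad\Ql(-n/2)\ \text{in degree }n-1.
\end{align}
This also holds in the model.

Now let $p\ge2$. At $O$ the Hessian of \eqref{local} in $(w,t)$ is nondegenerate. By the Morse lemma with parameters, $s\Phi$ is \'etale locally a hyperbolic quadratic form plus the critical value $\phi(X,Y)$. The points of $\Gamma$ and $\Gamma'$ are critical and have $s\Phi=0$. So $Y$ divides $\phi$, and $XY$ divides $\phi$ if $\mu=-1$. In both cases $\phi/s$ is regular on $\Sigma$, and Lemma \ref{laumon}(b) reduces the computation to $\Sigma$ with trivial phase.

If $\mu=1$, then $\Sigma=\A^2_{s,X}$ and the sheaf is extended by zero across $X=0$, so $\cB_O=0$. If $\mu=-1$, fact (4) shows that $\cB_O$ is $H^*(\mathbb{G}_m^2)(1-n/2)[2-n]$. Thus $H^n(\cB_O)$ has even weights, and its dimension is one less than the number of lines.

\smallskip
\emph{Step 4: $\cB$ at $P_i$.} By symmetry we consider $P_1$. Use the chart where all $X_i$, and all $U_{ij},V_{ij}$ with $i\ne1$, are nonzero. Put $s=1/x_1$, and for $i\neq 1$ put $w_{ij}=su_{ij}$ and $t_{ij}=v_{ij}/u_{ij}$. Replace $v_{11}$ by $v_{11}\prod_{i\ne1}\prod_jt_{ij}$. Then $(x_1,y_1,u_{1j},v_{1j})$ satisfy the equations of the model, and our chart is the product of the $(w,t)$-torus with the chart $X\ne0$ of the model. As in \eqref{local},
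\[
\Phi=\Phi_{\rm model}+\frac1s\sum_{i\ne1}\sum_j(1-t_{ij})(w_{ij}+C'_{ij})+\sum_{i\ne1}h_iy_i,
\]
where the $C'_{ij}$ are regular and independent of $w$. For $i\ne1$, $y_i$ is a unit times $s^{r-\mu}$, so the last sum can be ignored. By Lemma \ref{laumon}(b), the restriction of $\cB$ to $\Gamma^0\cup\{P_1\}$ is isomorphic to the complex $\cB(-r(p-1))[-2r(p-1)]$ of the model, restricted to an open neighbourhood of $P_1$ in its line. In particular, whether the boundary map
\begin{align}
\label{boundary} H^n(\cB_{P_i})\to H^{n+1}_c(\Gamma^0,\cB)=\Ql(-1-n/2)
\end{align}
vanishes does not depend on $p$, $i$, or the $J$'s and $K$'s.

We claim that $H^n(\cB_{P_i})$ has even weights. It suffices to treat the model. By \eqref{les}, \eqref{generic} and the excision sequence for $\Gamma^0\subset\Gamma$, it is enough to show that $H^*_c(G,\cL(\Phi))$ and $H^*(\cV,\cF)$ have even weights.

In the model $G=\mathbb{G}_m\times G'$, where the first coordinate is $y_1$ and $G'=\{\prod u_j=\prod v_j\}$. On $G'$ put $v_j=t_ju_j$, so that the phase is $\sum u_j(1-t_j)$. Stratify the torus $\prod t_j=1$ according to which $t_j$ equal $1$. On each stratum the compactly supported cohomology in the variables $u$ is constant with even weights. The strata are complements of unions of subtori in tori, so their cohomology also has even weights. This deals with $H^*_c(G,\cL(\Phi))$.

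If $\mu=-1$ then $\cV=G$, and duality deals with $H^*(\cV,\cF)$. If $\mu=1$ then $\cV=\A^1\times\{u,v\in\A^r:\prod u_j=\prod v_j\}$. This is a normal toric variety, whose orbits are products of coordinate tori and possibly $G'$. The dual of $H^*(\cV,\cF)$ is a twist of $H^*_c(\cV,\cL(-\Phi)\otimes R\iota_*\Ql)$, where $\iota:G\to\cV$ is the inclusion. By fact (4) each orbit contributes only even weights. The claim follows.

\smallskip
\emph{Step 5: conclusion.} By Steps 3 and 4, $H^n(\partial,\cB)$ has even weights. So does its quotient $H^{n+1}_c(G,\cL(\Phi))$, whose weights are therefore at most $n$ by fact (1).

The stalks of $\cB$ vanish above degree $n$. Together with \eqref{generic} and \eqref{les}, this shows that $H^d_c(G,\cL(\Phi))=0$ for $d>n+2$. It also shows that $H^{n+2}_c(G,\cL(\Phi))$ is the quotient of a sum of copies of $\Ql(-1-n/2)$, one for each line, by the images of the maps \eqref{boundary} and of $H^n(\cB_O)$. If this quotient has dimension $m$, then our trace is $mq+O(C^p)$.

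If the maps \eqref{boundary} are nonzero, then $m=0$ and we are done. Otherwise Step 3 shows that $m\ge1$ for every admissible choice of parameters. Take $p=2$. Then $\operatorname{Re}\tr(e_gTe_hT^*e_{-g}Te_{-h}T^*)\ge q-O(1)$ whenever $gh\neq 0$. But the sum of these traces over all $g,h\in\Fq$ is $q^2\sum_{x,y}|T(x,y)|^4\le r^4q^2$, and the terms with $gh=0$ contribute $O(q^2)$. For large $q$ this is a contradiction.
\endproof

\subsection{A new bound}
For positive integers $R_1,R_2<q$, define
\[
X_h=\frac1{R_1}\sum_{J=1}^{R_1}e_JTe_hT^*e_{-J},\qquad B=\frac1{R_2^2}\sum_{K,K'=1}^{R_2}X_{K-K'}.
\]

\begin{lemma}\label{few}
Suppose that $R_1\ge\Lambda^5$, and that either $R_1=R_2$ or $\mu=\nu=1$. Let $p$ be the least even integer with $p\ge16\Lambda/\log R_1$. Then any $D$ orthonormal vectors include one for which
\[
\langle Bv,v\rangle\ll R_2^{-1}+D^{-1/p}.
\]
\end{lemma}
\proof
Write $\|\cdot\|_p$ for the Schatten norm. First let $R_1=R_2=R$. The matrix $B$ is a compression of the Hermitian block matrix $\mathbf X=(R^{-1}X_{K-K'})_{K',K}$, so it suffices to show that $\|\mathbf X\|_p\ll1$. We may assume that $\|\mathbf X\|_p\ge1$.

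Now $\|\mathbf X\|_p^p$ is the expected value of
\[
t=\tr\prod_{i=1}^pe_{J_i}Te_{K_i-K_{i-1}}T^*e_{-J_i},
\]
where the $2p$ labels $J_i,K_i$ are independent and uniform in $\{1,\dots,R\}$. The indicator function of the event that the $J_i$ are distinct and the $K_i$ are distinct equals
\[
\sum_{\sigma,\sigma'\in S_p}\operatorname{sgn}(\sigma\sigma')\prod_i1_{J_i=J_{\sigma(i)}}1_{K_i=K_{\sigma'(i)}}.
\]
Multiply by $t$ and take expectations. The result is at most $C^p$ by Lemma \ref{trace}, and the pair of identity permutations contributes $\|\mathbf X\|_p^p$.

At most $(2p)^m$ pairs $(\sigma,\sigma')$ move exactly $m$ labels. For such a pair the conditions involve only those $m$ labels, and hold with probability at most $R^{-m/2}$. Fix these labels, and for each fixed $K_i$ average over a dummy index in its place. The conditional expectation of $t$ is then the trace of a product of $p$ block matrices. All but at most $2m$ of them equal $\mathbf X$. The others have blocks of norm at most $1/R$, and hence have norm at most $1$. By H\"older's inequality this trace is at most $\|\mathbf X\|_p^p(qR)^{2m/p}$. Therefore
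\[
\|\mathbf X\|_p^p\le C^p+\|\mathbf X\|_p^p\sum_{m\ge1}\big(2pR^{-\frac12}q^{\frac4p}\big)^m\le C^p+\thalf\|\mathbf X\|_p^p,
\]
since $q^{4/p}\le R^{1/4}$ and $R^{1/4}\ge6p$.

If $\mu=\nu=1$, apply the same argument to $\tr(X_hX_{-h})^{p/2}$, with the labels $J_i$ only. This gives $\|X_h\|_p\ll1$ for every $h\ne0$. Hence $\|B-R_2^{-1}X_0\|_p\ll1$, which suffices because $\|X_0\|\le1$.
\endproof

\proof[Proof of Theorem \ref{bilinear}]
If $\mu=\nu=1$, assume that $M\le N$ and put $H_1=q/M$, $H_2=q/N$. Otherwise put $H_1=H_2=H$. In view of \eqref{trivial}, we may suppose that $\log H_1\ge\Lambda^{1/2}$ and $H_2\ge\Lambda^{100}$.

Let $\lambda$ be the norm of the submatrix of $T_a$ with rows $m\le M$ and columns $n\le N$. Choose unit vectors $\alpha,\beta$ supported in these ranges such that $T_a\beta=\lambda\alpha$ on $[1,M]$. Put
\[
b=\Big\lfloor\frac{\log H_2}{10\log\Lambda}\Big\rfloor\ \text{ if }\mu=\nu,\qquad b=\lfloor H_2^{1/4}\rfloor\ \text{ if }\mu\ne\nu.
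\]
Divide the first $b\lceil3\Lambda\rceil$ primes into sets of size $b$. An integer below $q$ has fewer than $\frac32\Lambda$ prime factors. So for one of these sets $\mathcal P$, the restriction $\alpha'$ of $\alpha$ to the integers with no prime factor in $\mathcal P$ has $\|\alpha'\|^2\ge\frac12$. Note that $\langle T_a\beta,\alpha'\rangle=\lambda\|\alpha'\|^2$.

If $\mu=\nu$, let $d$ be the product of the primes in $\mathcal P$, let $a'=ad^{-\mu}$, and consider the $D=2^b$ pairs $(d_1,d_2)$ with $d_1d_2=d$. If $\mu\ne\nu$, let $a'=a$ and consider the $D=b$ pairs with $d_1=d_2\in\mathcal P$. In both cases $d_1,d_2\le H_2^{1/3}$. For each pair define unit vectors $v,w$ by
\[
v_{d_1m}=\alpha'_m/\|\alpha'\|,\qquad w_{d_2n}=\beta_n,
\]
all other entries being zero. They are supported in $[1,qH_1^{-2/3}]$ and $[1,qH_2^{-2/3}]$ respectively, and $\langle T_{a'}w,v\rangle\ge\lambda/2$. The $D$ vectors $v$ have disjoint supports.

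Form $B$ from $T=T_{a'}$ with $R_i=\lfloor H_i^{1/3}\rfloor$. Then $B$ is the average of $e_JT\Psi T^*e_{-J}$, where $\Psi$ is the diagonal matrix with entries $|R_2^{-1}\sum_Ke(Ky/q)|^2$. These entries are at least $\frac14$ on the support of $w$. Also $\|e_{-J}v-v\|\ll H_1^{-1/3}$ for $J\le R_1$. Hence
\[
\|\Psi^{\frac12}T^*e_{-J}v\|\ge\thalf|\langle e_{-J}v,Tw\rangle|\ge\tfrac14\lambda-O(H_1^{-\frac13}).
\]
So $\lambda\ll\langle Bv,v\rangle^{1/2}+H_1^{-1/3}$ for every $v$, and Lemma \ref{few} gives
\[
\lambda\ll H_2^{-\frac16}+D^{-\frac1{2p}},\qquad p\ll\Lambda/\log H_1.
\]
Inserting the value of $D$ proves all three assertions.
\endproof

\subsection{The case $k=1$ of the fourth moment}
We prove Theorem \ref{mixed} for the average $\E$. Let $\omega=i^{-\kappa}\g(\chi)$ be the root number. Then
\[
L(\thalf,\chi)^3\overline{L(\thalf,\chi)}=\omega|L(\thalf,\chi)|^4=\overline\omega L(\thalf,\chi)^4,
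\]
so this will also prove \eqref{twist1} for $k=1$.

Fix a smooth real function $W$ supported in $[-1,1]$ with $\sum_{u\in\mathbb{Z}}W(x-u)=1$. Then $L(\frac12,\chi)=\sum_{u\in\mathbb{Z}}A_u$, where
\begin{align}
\label{dual} A_u=\sum_n\frac{\chi(n)}{\sqrt n}W\Big(\log\frac n{\sqrt q}-u\Big)=\omega\sum_n\frac{\overline\chi(n)}{\sqrt n}W^*\Big(\log\frac n{\sqrt q}+u\Big).
\end{align}
The second expression comes from the functional equation, with
\[
W^*(x)=\frac1{2\pi i}\int_{(0)}\widetilde W(z)\pi^z\frac{\Gamma(\frac14+\frac{\kappa-z}2)}{\Gamma(\frac14+\frac{\kappa+z}2)}e^{zx}\,dz,\qquad\widetilde W(z)=\int_{\mathbb R} W(x)e^{zx}\,dx.
\]
Moving the contour gives $W^*(x)\ll\min(e^{x/2},e^{-Ax})$. Thus the coefficients of the dual sum in \eqref{dual} are $O(M^{-1/2}(1+n/M)^{-A})$ with $M=\sqrt qe^{-u}$. Since $\widetilde W(2\pi im)=1_{m=0}$ for $m\in\mathbb{Z}$, Poisson summation gives $\sum_{u\in\mathbb{Z}}W^*(x+u)=1$.

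\begin{lemma}\label{block}
If $I\subset[-\Lambda,\Lambda]$ consists of at most $w$ consecutive integers, then $\E|\sum_{u\in I}A_u|^4\ll w^3\Lambda$.
\end{lemma}
\proof
Consider a Dirichlet polynomial with coefficients $O(n^{-1/2})$ supported in $[Xe^{-w-2},X]$. The solutions of $n_1n_2=n_3n_4$ have the form $(ab,cd,ac,bd)$. Summing over $d,c,b,a$ in turn, we see from \eqref{ls} that its fourth moment is $O((1+X^2/q)w^3\log2X)$. This handles the terms with $u<0$. For $u\ge0$ we apply it to the dual sums, splitting their exponentially decaying tails into pieces with $w=1$.
\endproof

We have to sum
\[
c(\mathbf u)=\E\,\overline\omega A_{u_1}A_{u_2}A_{u_3}A_{u_4}
\]
over $\mathbf u\in\mathbb{Z}^4$. By \eqref{dual} we may assume that all $|u_i|\le\Lambda$. Fix a small $\epsilon$ and put $\Delta=\Lambda^\epsilon$. Call $\mathbf u$ \emph{short} if two of its coordinates have sum at most $-\Delta$. Otherwise call it \emph{good} if its coordinates can be split into two pairs whose sums satisfy $s,s'\ge\Delta$ and $ss'\ge\Lambda^{1+\epsilon}$. Call the remaining $\mathbf u$ \emph{bad}. When discussing a single $\mathbf u$ we arrange that $u_1\le u_2\le u_3\le u_4$.

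\smallskip
\emph{Good vectors.} Replace all four factors by their duals. The pair with sum $s$ gives a Dirichlet series with coefficients $O(d(m)M^{-1/2}(1+m/M)^{-A})$, where $M=qe^{-s}$. By \eqref{ls} we can truncate it at $m\le qe^{-s/2}$, and the other pair at $qe^{-s'/2}$, with error $O(\Lambda^{-A})$. The remaining power of $\omega$ is $\omega^3$. So \eqref{orth} and the last assertion of Theorem \ref{bilinear}, with $r=3$, give $c(\mathbf u)\ll\Lambda^{-A}$.

\smallskip
\emph{Short vectors.} Replace $A_{u_4}$ by its dual and use \eqref{orth0}. This gives the congruence $n_1n_2n_3\equiv\pm m \bmod q$. Here $n_1n_2n_3\asymp N=q^{3/2}e^{u_1+u_2+u_3}$, the sum over $m$ has length $M=q^{1/2}e^{-u_4}$, and $MN\le q^2e^{-\Delta}$.

If $MN\le q^{19/10}$, the terms with $n_1n_2n_3\ne m$ contribute $O(q^{\epsilon-1}(MN)^{1/2})$ by the divisor bound. If $MN>q^{19/10}$, then $u_1+u_2\ge-\Lambda/10$, and so $N\ge q^{27/20}$. Shiu's theorem \cite{shi} then bounds the sum of $d_3(n)$ over $n\asymp N$ in a reduced class modulo $q$ by $O(N\Lambda^2/q)$. So these terms contribute $O(\Lambda^2(MN)^{1/2}/q)$. The error in \eqref{orth0} is no larger. Hence $c(\mathbf u)=D(\mathbf u)+O(\Lambda^{-A})$, where
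\[
D(\mathbf u)=\sum_{n_1,n_2,n_3}\frac1{n_1n_2n_3}W^*\Big(\log\frac{n_1n_2n_3}{\sqrt q}+u_4\Big)\prod_{i=1}^3W\Big(\log\frac{n_i}{\sqrt q}-u_i\Big).
\]

Define $D(\mathbf u)$ by this formula for all $\mathbf u\in\mathbb{Z}^4$, with a largest coordinate in the role of $u_4$. It vanishes unless all $u_i\ge-\Lambda/2-1$, and
\begin{align}
\label{diag} D(\mathbf u)\ll e^{-|\Lambda+u_1+u_2+u_3+u_4|/2}.
\end{align}
So the vectors whose largest coordinate is repeated contribute $O(\Lambda^2)$ to $\sum D(\mathbf u)$. Put $\rho=n_1n_2n_3\max(n_i)/q$. The sum of the weight $W^*$ over $u_4>\max(u_1,u_2,u_3)$ is $1_{\rho<1}+O(\min(\rho,\rho^{-1})^{1/2})$. Therefore
\begin{align}
\label{mainterm} \sum_{\mathbf u\in\mathbb{Z}^4}D(\mathbf u)=4\sum_{\rho<1}\frac1{n_1n_2n_3}+O(\Lambda^2)=\frac{\Lambda^3}6+O(\Lambda^2).
\end{align}
In the last step we used that, with $x_i=\log n_i$, the condition $\rho<1$ describes the quarter of the simplex $x_1+\dots+x_4=\Lambda$ in which $x_4$ is largest.

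\smallskip
\emph{Bad vectors.} Let $t=\max|u_i|$. Suppose that $t\ge\Lambda^{1/2+\epsilon}$, and put $w=\Lambda^{1+\epsilon}/t\ge\Delta$. Since $u_1+u_2>-\Delta$, we have $u_2>-\Delta/2$ and $u_4\ge t-\Delta$. So $u_3+u_4\ge u_2+u_4\ge t/2$. As $\mathbf u$ is not good, both $u_1+u_2$ and $u_1+u_3$ are $O(w)$. One of $u_1+u_4$ and $u_2+u_3$ is at least $t/6$, and so the other is $O(w)$. It follows that $\mathbf u$ lies within $O(w)$ of the line spanned by $(-1,1,1,1)$ or by $(0,0,0,1)$.

For each bad $\mathbf u$, take the dyadic cube containing it whose side is the largest power of $2$ not exceeding $\min(\Lambda^{1/2},\Lambda^{1+\epsilon}/t)$. The maximal cubes among these are disjoint. By H\"older's inequality and Lemma \ref{block}, the sum of $c(\mathbf u)$ over a cube of side $w$ is $O(w^3\Lambda)$. The range $t\le\Lambda^{1/2+\epsilon}$ gives $O(\Lambda^{4\epsilon})$ cubes, and each larger dyadic range of $t$ gives $O(t/w)$ cubes. Their total contribution is
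\[
\ll\Lambda^{\frac52+4\epsilon}+\sum_{\substack{t\ge\Lambda^{1/2+\epsilon}\\ t\text{ dyadic}}}\frac{\Lambda^{3+2\epsilon}}t\ll\Lambda^{\frac52+4\epsilon}.
\]

Outside these cubes every vector is good or short. A vector that is good or lies in one of the cubes has $\sum u_i\ge-O(\Lambda^{1/2})$, so by \eqref{diag} its contribution to \eqref{mainterm} is negligible. This proves Theorem \ref{mixed}. \qed

\subsection{The remaining cases}
We now complete the proof of \eqref{twist1} and \eqref{twist2} for the average $\E$. By conjugation we may take $k\ge1$, and $k\ge2$ in \eqref{twist1}. Let $(L,\lambda,j)$ denote either $(L(\frac12,f\otimes\chi),\lambda_f,1)$ or $(L(\frac12,\chi)^2,d,4)$, so that $\sum_{n\le x}\lambda(n)^2\ll x(\log2x)^{j-1}$. The approximate functional equation \cite[Theorem 5.3]{ik} gives
\[
L=Z+\eta\g^2\overline Z,\qquad Z=\sum_n\frac{\lambda(n)\chi(n)}{\sqrt n}V\Big(\frac nq\Big).
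\]
Here $|\eta|=1$, both $\eta$ and $V$ depend on $\chi$ only through $\kappa$, and $|V(x)|+|xV'(x)|\ll(1+x)^{-A}$.

Put $H=\exp(\Lambda^{1/2+\epsilon})$. Let $Z_0$ be the part of $Z$ with $n\le q/H$, and let $L_0=Z_0+\eta\g^2\overline{Z_0}$. By \eqref{ls}, applied dyadically for $n>q$,
\[
\E|Z_0|^2\ll\Lambda^j,\qquad\E|Z-Z_0|^2\ll\Lambda^{j-1}\log H.
\]
By the Cauchy--Schwarz inequality we may replace $L$ by $L_0$, obtaining
\[
\E\,\g^k|L|^2=2\,\E\,\g^k|Z_0|^2+\overline\eta\,\E\,\g^{k-2}Z_0^2+\eta\,\E\,\g^{k+2}\overline{Z_0}^2+O(\Lambda^{j-\frac14+\epsilon}).
\]
By \eqref{orth} and Theorem \ref{bilinear}, the first mean on the right is $O(\Lambda^{-A})$ for $k\ge2$. The same holds for the second when $k\ge3$, and for the third when $k\ge1$.

If $k=1$, then $\lambda=\lambda_f$, and the first two means have kernels $q^{-1/2}e(\pm n\overline m/q)$ and $q^{-1/2}e(\pm mn/q)$. As in \cite{kz}, we apply Wilton's bound \eqref{wilton} to the sum over $n$ and estimate the sum over $m$ trivially. This gives $O(\Lambda^{O(1)}H^{-1/2})$.

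If $k=2$, the second mean leads by \eqref{orth0} to the congruence $mn\equiv\pm1\bmod q$. The term $m=n=1$ contributes $O(1)$. Let $\mathcal N$ count the other solutions in dyadic ranges $m\asymp M$, $n\asymp N$, where $M,N\le q/H$. The divisor bound gives $\mathcal N\ll q^{\epsilon-1}MN$. For $MN\ge q^{7/4}$, completion and Weil's bound give $\mathcal N\ll MN/q$. Each $m$ and each $n$ occurs in at most two solutions. So by H\"older's inequality and \eqref{rs}, or its analogue for $d(n)$, these ranges contribute
\[
\ll\Lambda^{O(1)}\mathcal N^{\frac12}(MN)^{-\frac14}\ll\Lambda^{O(1)}H^{-\frac12}.
\]

This proves \eqref{twist1} and \eqref{twist2}. The two asymptotics in Theorem \ref{main} now follow from \eqref{fourth}, \eqref{second} and Weyl's criterion. \qed

\end{document}
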